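\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Mod}{{\mathcal M}}
\newcommand{\MB}{{\mathcal M}_{\mathrm B}}
\newcommand{\Hdg}{{\mathcal H}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\Lev}{{\mathsf L}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\fsp}{f_{\mathrm{sp}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

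\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\title{A non-abelian Bogomolov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The character variety of a smooth complex projective variety carries a natural height that vanishes at the direct factors of integral variations of Hodge structure. We prove that every subvariety with Zariski dense small points is, up to normalization, a finite quotient of an algebraic torus. In particular this describes the Zariski closure of an arbitrary set of integral variations of Hodge structure of fixed rank, with no restriction on their trace fields. The proof rests on an arithmetic form of the comparison behind the Geometric $P=W$ conjecture, between the size of the Higgs field and the distance to the boundary of the Betti space.
\end{abstract}

\maketitle

\section*{Introduction and statement of main results}

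Let $X$ be a smooth connected complex projective variety, $\Gamma$ its fundamental group, and $\MB=\MB(X,n)$ the affine variety over $\Q$ that parameterizes semisimple representations $\Gamma\to\GL_n$. Non-abelian Hodge theory identifies $\MB(\C)$ with a moduli space of Higgs bundles. The $P=W$ conjectures ask what this transcendental identification knows about the algebraic structure of $\MB$. Szab\'o \cite{Sz} proved both the cohomological conjecture and the geometric conjecture of \cite{KNPS} for the Painlev\'e spaces. For compact curves and arbitrary rank, see \cite{MS,HMMS} for the first and \cite{HS} for the second. The mechanism used in \cite{Sz} is that traces of monodromy grow like the exponential of the size of the Higgs field. We show here that the same mechanism controls the arithmetic of $\MB$.

Let $\Hdg\subset\MB(\C)$ be the compact set of local systems underlying a polarizable complex variation of Hodge structure. The conjugation invariant functions of $\rho$ that are integer polynomials in the entries of the matrices $\rho(\gamma)$ form a finitely generated ring $\mathcal R$ \cite{Ses}. Choose generators $\bt=(t_1,\dots,t_l)$. For a point $z$ of $\MB$ over a number field $\K$, set
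$$
 \hat h(z)=\frac1{[\K:\Q]}\Big(\sum_{\sigma:\K\to\C}\log\big(1+\dist(\bt(\sigma z),\bt(\Hdg))\big)+\sum_p\sum_{\sigma:\K\to\Qb_p}\log^+|\bt(\sigma z)|_p\Big),
$$
where $|\bt|_p=\max_i|t_i|_p$. Up to bounded factors, $\hat h$ does not depend on $\bt$. It vanishes exactly at the integral points all of whose conjugates lie in $\Hdg$. We call these \emph{integral Hodge points}. They include all complex direct factors of polarizable $\Z$-variations of Hodge structure \cite{Del}, hence all local systems of geometric origin. For $n=1$ they are the torsion points, and $\hat h$ is comparable to the Weil height.

We say that an irreducible variety is \emph{of torus type} if its normalization over $\C$ is the quotient of $(\C^\times)^m$, $m\geq0$, by a finite group of algebraic automorphisms.

\begin{theorem}\label{thm:main}
Let $Z\subset\MB(X,n)$ be an irreducible closed subvariety over $\Qb$. Assume that $\{z\in Z(\Qb):\hat h(z)<\varepsilon\}$ is Zariski dense in $Z$ for every $\varepsilon>0$. Then $Z$ is of torus type.
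\end{theorem}

\begin{theorem}\label{thm:MM}
Let $X$ and $n$ be arbitrary.
\begin{enumerate}
\item The Zariski closure of any set of integral Hodge points of $\MB(X,n)$ is a finite union of varieties of torus type.
\item There is an $\varepsilon>0$ such that the points with $\hat h<\varepsilon$ lie in finitely many subvarieties of torus type. If $X$ is a curve of genus at least $2$ and $n\geq2$, these are proper subvarieties.
\end{enumerate}
\end{theorem}

For $n=1$, Theorem~\ref{thm:main} says that $Z$ is a translate of a subtorus. This is the geometric part of the theorems of Laurent \cite{Lau} and S.\;Zhang \cite{Zh2}. As in that case, the point is that $Z$ is arbitrary: it need not be a component of $\MB$, or be invariant under the $\C^\times$-action on Higgs bundles. We do not prove that the integral Hodge points of $Z$ come from torsion points of the torus.

In higher rank, Deligne \cite{Del} proved finiteness of $\Z$-variations of given rank, which covers trace fields of bounded degree. Esnault--Kerz \cite{EK} and Budur--Wang \cite{BW} made conjectures implying that local systems of geometric origin are dense in $\MB$. Landesman and Litt \cite{LL} disproved these by showing that on an analytically very general curve of genus $g$, integral Hodge points of rank less than $2\sqrt{g+1}$ have finite monodromy. Infinite families parameterized by tori were found on the four-punctured sphere by Lam and Litt \cite{LamL}. Our results hold for every $X$ and every rank, and do not assume Simpson's conjecture \cite[Conjecture~12.4]{Sim3} that integral Hodge points come from geometry. Breuillard's gap theorem \cite{Bre} concerns a different height, which is positive at non-unitary variations.

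The proof compares two plurisubharmonic functions with the energy $f$ of the Higgs field. First, $\sqrt f$ is approximated by Green functions of nef adelic divisors. This alone is not enough, because $f$ does not vanish on $\Hdg$. Averaging over the twistor sphere, we construct on every $Z$ a plurisubharmonic function $u=\sqrt f+o(1)$ that does vanish on $\Hdg$, away from a pluripolar set. Small points force $u$ to solve the homogeneous Monge--Amp\`ere equation, and this forces $Z$ to be flat.

Section~\ref{sec:prep} collects the results that we quote. The two functions are constructed in Sections~\ref{sec:green} and~\ref{sec:twistor}, and compared in Section~\ref{sec:small}. Section~\ref{sec:flat} proves flatness, Section~\ref{sec:proof} proves the theorems, and Section~\ref{sec:PVI} treats the Painlev\'e VI surfaces.

\section{Preparatory material}\label{sec:prep}

\subsection{Reduction to curves}\label{ssec:curves}

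Pull-back by a morphism $X'\to X$ is given by integer polynomials in $\bt$ and maps $\Hdg(X)$ into $\Hdg(X')$. As $\Hdg$ is compact, it increases $\hat h$ at most by a constant factor. Taking $X'=X$ proves the independence of $\bt$ claimed above. If $X'$ is a smooth complete intersection curve of high degree in $X\times\mathbb P^2$, pull-back is a closed embedding by the Lefschetz theorem. So until Section~\ref{sec:proof} we let $X$ be a curve of genus at least $2$, with its hyperbolic metric.

Fix a partition $n=\sum n_i$. Let $\Mod=\prod\MB(X,n_i)$, and let $\Mod^s$ be the product of the irreducible loci. The direct sum map $\Mod\to\MB(X,n)$ is finite, and we pull back $\bt$, $\hat h$ and $\Hdg$ by it. For a subvariety $Z\subset\Mod$ we write $Z^\circ=Z^{\mathrm{reg}}\cap\Mod^s$. We abbreviate plurisubharmonic to psh, and put $dd^c=2i\partial\bar\partial$. The letter $C$ denotes constants.

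\subsection{Higgs bundles}

We use the following standard facts \cite{Hit,Cor,Sim1,Sim2}.

(H1) The space $\Mod(\C)$ is homeomorphic to the corresponding quasi-projective moduli space of Higgs bundles $(\E,\Phi)$. The Hitchin map $h=(\tr\Phi^j)_{j\leq n}$ is proper. The flow $\varphi_t(\E,\Phi)=(\E,e^t\Phi)$ has fixed locus $\Hdg$, and $\varphi_t(z)$ converges to a point of $\Hdg$ as $t\to-\infty$.

(H2) For $g\in\GL_n(\C)$ let $\kappa(g)\in\R^n$ be the decreasing sequence of logarithms of its singular values. Give the space of Hermitian metrics on $\C^n$ the distance $|\kappa|$. Let $f(\rho)$ be the minimum of $\int_X|dk|^2$ over $\rho$-equivariant maps $k$ from the universal cover of $X$ to this space. The function $f$ is continuous and proper. By the Bochner formula the minimizer satisfies $\sup|dk|^2\leq Cf$. Therefore
\begin{equation}\label{eq:growth}
 \sup|\Phi|^2\leq Cf,\qquad \log^+|\bt|\leq C(1+\sqrt f).
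\end{equation}

(H3) The $L^2$ metric makes $\Mod^s$ a real analytic hyperk\"ahler manifold. We scale it so that $f=\frac12\|\Phi\|^2$. Let $I$ be the Dolbeault and $J$ the Betti complex structure, and $K=IJ$. The generator of $\varphi_t$ is $Y=\nabla f$, the harmonic part of the deformation $(0,\Phi)$. The flow preserves $I$ and multiplies $\omega_J+i\omega_K$ by $e^t$. For the Hessian $S=\nabla Y$ this means
\begin{equation}\label{eq:S}
 SI=IS,\qquad SJ+JS=J,\qquad SK+KS=K .
\end{equation}
In particular $dd^cf=\omega_J$. Complex notions refer to $J$ unless we say otherwise.

(H4) Let $\nabla$ be the Chern connection of the harmonic metric. The monodromy $\nu_\lambda$ of $\nabla+\lambda^{-1}\Phi+\lambda\Phi^*$ trivializes the twistor space holomorphically over $\C^\times$ \cite[Section~4]{Sim3}. Put
$$
 c=\tanh\tau,\qquad s=1/\cosh\tau,\qquad J_\tau=cI+sJ,\qquad F_\tau=(\nu_{e^{-\tau}})^{-1}.
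$$
Then $F_\tau:(\Mod^s,J)\to(\Mod^s,J_\tau)$ is a biholomorphism and $F_0$ is the identity. The map $\nu$ is holomorphic and is invariant under rotating $\Phi$ and $\lambda$ together. Hence $F_\tau$ is the flow of the time-dependent vector field
\begin{equation}\label{eq:V}
 J_\tau IY=-(c+sK)Y .
\end{equation}

(H5) A positive power $\LL$ of $\det R\Gamma(X,\E\otimes K_X^{1/2})^{-1}$ descends to the Higgs moduli space and is ample on the fibres of $h$. It has a continuous Hermitian metric, smooth on $\Mod^s$, whose Chern form there is a positive multiple of $\omega_I$. See \cite[Theorem~6.3]{BS}, and \cite[Sections~5,~6]{Fan} for the singular points.

\subsection{Heights}

Heights and adelic metrics are taken over $\Q$. A sequence of points of a variety is \emph{generic} if no subsequence lies in a proper closed subset.

(A1) Let $\overline L$ be an ample $\Q$-line bundle with a semipositive adelic metric on a projective variety of dimension $m$. Along any generic sequence,
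$$
 \liminf h_{\overline L}(z_j)\geq \overline L^{m+1}/((m+1)L^m).
$$
If all algebraic points have non-negative height, so do all effective cycles, and $\overline L$ is called \emph{nef} \cite[Theorem~1.10]{Zh3}. For a section $x_0$ with Green functions $g_v=-\log\|x_0\|_v$, the number $\overline L^{m+1}$ is the height of $\operatorname{div}x_0$ plus $\sum_v\int g_v\,c_1(\overline L)_v^m$ \cite{CLT}.

(A2) Let a product $G$ of general linear groups act linearly over $\Z$ on a lattice $\mathbf W$, with a Hermitian norm invariant under the unitary subgroup. Then $\mathcal O(1)$ descends to an ample $\Q$-line bundle on $\mathbb P(\mathbf W)^{\mathrm{ss}}/\!\!/G$. The norms $\inf_{k\in G(\Qb_v)}\|kx\|_v$ on its dual define a semipositive adelic metric; at finite places this is the model metric given by $\Z[\mathbf W]^G$ \cite{Bur,Zh1,Zh4,Mac}.

\section{The energy as a Green function}\label{sec:green}

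\begin{prop}\label{prop:green}
For every $0<\varepsilon<1$ there are a morphism from $\MB$ to a projective variety over $\Q$, an ample $\Q$-line bundle $\overline L$ on that variety with a nef adelic metric, and a section with non-negative Green functions $g_v$, such that on $\MB$
$$
 (1-\varepsilon)\sqrt f\leq g_\infty\leq\sqrt f+\varepsilon,\qquad g_p\leq C_\varepsilon\log^+|\bt|_p\quad\text{for all }p .
$$
\end{prop}

In particular $\sqrt f\leq C\log(2+|\bt|)$. What will matter is that the additive error in the upper bound is small. We first replace $X$ by a finite graph, using mollification by barycentres in the spirit of \cite{KS}.

\begin{lem}\label{lem:graph}
For every $\eta>0$ there is a finite oriented graph, with weights $w_e>0$ and elements $\gamma_e\in\Gamma$ on its edges $e:e^-\to e^+$, such that for all $\rho$
$$
 f(\rho)\leq\inf_{(k_i)}\sum_e w_e\big|\kappa\big(k_{e^+}\rho(\gamma_e)k_{e^-}^{-1}\big)\big|^2\leq(1+\eta)f(\rho).
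$$
Here there is one $k_i\in\GL_n(\C)$ for each vertex.
\end{lem}

\begin{proof}
Let $p(x,y)$ be a probability kernel on the hyperbolic plane that depends only on $d(x,y)$, with $\sqrt{p(x,\cdot)}$ smooth and of compact support. Define $\mathsf I$ and $\mathsf D$ by
$$
 \int\frac{(\partial_\xi p)^2}{p}\,dy=\mathsf I\,|\xi|^2,\qquad \mathsf D=\iint p(x,y)p(x,y')d(y,y')^2\,dy\,dy',
$$
where $\xi$ is a tangent vector at $x$. A Euclidean Gaussian has $\mathsf{ID}=4$. By truncating and shrinking it we can make $\mathsf{ID}$ as close to $4$ as we wish. Take a $\Gamma$-invariant partition into small cells $\Omega_i\ni y_i$, and put $\phi_i(x)=\int_{\Omega_i}p(x,y)dy$. By Cauchy--Schwarz, $\sum_i(\partial_\xi\phi_i)^2/\phi_i\leq\mathsf I|\xi|^2$. For an equivariant family of Hermitian metrics $(k_i)$ set
$$
 D(k)=\frac{\mathsf I}2\int_X\sum_{i,j}\phi_i\phi_j\,d(k_i,k_j)^2 .
$$
This is a finite sum of the required form.

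Let $b(x)$ be the barycentre of the $k_i$ with weights $\phi_i(x)$, and $v_i=\exp_b^{-1}k_i$. Differentiate $\sum\phi_iv_i=0$. In non-positive curvature the Hessian of $d^2/2$ is at least the identity, so $|db(\xi)|\leq|\sum\partial_\xi\phi_i\,v_i|$. By Bessel's inequality, and because $\exp_b^{-1}$ does not increase distances,
$$
 |db|^2\leq\mathsf I\sum\phi_i|v_i|^2=\frac{\mathsf I}2\sum\phi_i\phi_j|v_i-v_j|^2\leq\frac{\mathsf I}2\sum\phi_i\phi_j\,d(k_i,k_j)^2 .
$$
Thus $f\leq D(k)$.

Now let $k$ be harmonic. By Cauchy--Schwarz along geodesics and invariance of the Liouville measure,
$$
 \int_X\iint p(x,y)p(x,y')\,d(k(y),k(y'))^2\leq\frac{\mathsf D}2f .
$$
Take $k_i=k(y_i)$. Since $k$ is $C\sqrt f$-Lipschitz, $D(k)\leq(\mathsf{ID}/4+o(1))f$ as the cells shrink, uniformly in $\rho$.
\end{proof}

The next lemma will give nefness. A related positivity statement for zero-cycles is proved in \cite{RS}. For a Hermitian vector bundle $V$ over $\mathcal O_\K$, let $\xi(x)$ be the largest $\mu$ such that $x$ lies in the step of slopes $\geq\mu$ of its Harder--Narasimhan filtration. Extend $\xi$ to tensor constructions on several bundles by splitting the filtrations and taking the smallest weight that occurs in $x$. Sums over places carry the usual weights.

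\begin{lem}\label{lem:slope}
Let $V^-,V^+$ have rank $n$. Let $x_r\in\Hom(\Lambda^rV^-_\K,\Lambda^rV^+_\K)$ be a non-zero element of the Zariski closure of the set of maps $\Lambda^rg$. Then
$$
 \sum_v\log\|x_r\|_{\mathrm{op},v}\geq-\xi(x_r).
$$
\end{lem}

\begin{proof}
After enlarging $\K$, the map $x_r$ is the leading coefficient of $\Lambda^rg$ for some $g\in\GL_n(\K((t)))$. Multiply $g$ by a power of $t$ so that its $r$-th elementary divisor is a unit. Its graph then specializes to an $n$-dimensional subspace $U\subset V^-_\K\oplus V^+_\K$. The Pl\"ucker vector $x$ of $U$ has component $x_r$ in $\Lambda^{n-r}V^-\otimes\Lambda^rV^+$. This identification twists by $\det V^-$, which changes both sides of the inequality equally.

At each place, $U$ has a basis whose projections to $V^-$ and $V^+$ are orthogonal families, of lengths $a_i$ and $b_i$, possibly zero. Order it so that $b_i/a_i$ decreases. The singular values of $x_r$ are, up to a common factor, the products $\prod_{i\in A}b_i\prod_{i\notin A}a_i$ with $|A|=r$. Since $x_r\neq0$, we can twist $V^+$ by a Hermitian line bundle so that at every place $b_i\geq a_i$ for $i\leq r$ and $b_i\leq a_i$ for $i>r$. Again both sides change equally. Make $U$ a Hermitian bundle by declaring these bases orthogonal, with lengths $\max(a_i,b_i)$. Then
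$$
 -\widehat{\deg}\,U=\sum_v\log\|x_r\|_{\mathrm{op},v},
$$
and both projections have norm at most $1$ at every place.

Give $U$ the filtration induced from $V^-\oplus V^+$. Its graded piece of index $\mu$ is an extension of two bundles, each of which injects with norms at most $1$ into a semistable bundle of slope $\mu$. So this piece has slope at most $\mu$. Summing, $\widehat{\deg}\,U\leq\xi(x)\leq\xi(x_r)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:green}]
Apply Lemma~\ref{lem:graph} with $\eta$ small. Choose a finite set $\Lambda$ of families $\lambda=(\lambda_e)$ of decreasing vectors in $\Q^n$ such that, for all families $(\kappa_e)$ of decreasing vectors,
$$
 (1-\varepsilon)\Big(\sum w_e|\kappa_e|^2\Big)^{1/2}\leq\max_{\lambda\in\Lambda}\sum_e\la\lambda_e,\kappa_e\ra\leq\Big(\frac1{1+\eta}\sum w_e|\kappa_e|^2\Big)^{1/2}.
$$
For a sufficiently divisible $N$ put
$$
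 U_{\lambda,e}=(\det)^{N\lambda_{e,n}}\otimes\bigotimes_{r<n}\Sym^{N(\lambda_{e,r}-\lambda_{e,r+1})}\Lambda^r\Z^n,\qquad
 \mathbf W=\Z\oplus\bigoplus_{\lambda\in\Lambda}\bigotimes_e\End U_{\lambda,e}.
$$
A family $(g_e)$ of invertible matrices defines a vector $x(g)=(1,(\otimes_eU_{\lambda,e}(g_e))_\lambda)$ of $\mathbf W$. This map is equivariant for the group $G$ of families $(k_i)$. Its image is semistable because the first coordinate $x_0$ is invariant. Let $\mathcal X\subset\mathbb P(\mathbf W)$ be the closure of the image. Taking $g_e=\rho(\gamma_e)$ gives a morphism $\MB\to\mathcal X^{\mathrm{ss}}/\!\!/G$. Let $\overline L=\frac1N\overline{\mathcal O(1)}$ as in (A2). The section $x_0$ has Green functions
$$
 g_v=\frac1N\inf_{k}\log\|k\cdot x(g)\|_v\geq0 .
$$
The operator norm of $U_{\lambda,e}(g)$ is $\exp N\la\lambda_e,\kappa(g)\ra$, and $\dim\mathbf W$ grows polynomially in $N$. This gives the bounds on $g_\infty$ for large $N$. The generators of $\Z[\mathbf W]^G$ pull back to elements of $\mathcal R$, which gives the bound on $g_p$.

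It remains to prove nefness. Let $x$ be an algebraic semistable vector over $\mathcal X$, and take $k_v\in G(\K_v)$, trivial for almost all $v$, with $\K$ as large as needed. We must show $\sum_v\log\|k_vx\|_v\geq0$. The $k_v$ define a Hermitian bundle at each vertex, and hence a function $\xi$ on $\mathbf W_\K$. Semistability gives $\xi(x)\leq0$, since otherwise a nearby rational cocharacter would drive $x$ to $0$. If $x_0\neq0$ we conclude by the product formula. Otherwise some component $x_\lambda\neq0$ has $\xi(x_\lambda)\leq0$. Up to a scalar, $x_\lambda$ is a tensor product of powers of determinants and symmetric powers of maps as in Lemma~\ref{lem:slope}. Both $\xi$ and $\log\|\cdot\|_{\mathrm{op}}$ are additive on such products, and the lemma is an equality for determinants. Hence $\sum_v\log\|k_vx\|_v\geq-\xi(x_\lambda)\geq0$.
\end{proof}

\section{The twistor potential}\label{sec:twistor}

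Let $Z\subset\Mod_\C$ be an irreducible closed subvariety of dimension $m\geq1$ that meets $\Mod^s$. Write $\MA(u)=(dd^cu/2\pi)^m$ and
$$
 W_\tau=Y-\frac cs\,KY .
$$

\begin{prop}\label{prop:twistor}
There is a psh function $u\geq0$ on $Z^\circ$ with the following properties.
\begin{enumerate}
\item The difference $u^2-f$ is bounded.
\item We have $u=0$ on $\Hdg\cap Z^\circ$ outside a pluripolar subset of $Z^\circ$.
\item If $\int u\,\MA(u)=0$, then at every point of $Z^\circ$
\begin{equation}\label{eq:equality}
 Y\in TZ^\circ\quad\text{and}\quad dF_\tau(Y)=W_\tau\quad\text{for all }\tau .
\end{equation}
\end{enumerate}
\end{prop}

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\Phi$, and put
$$
 \fsp=\tfrac12\sum\|\lambda_i\|^2,\qquad \Delta=f-\tfrac12|Y|^2 .
$$
The function $\fsp$ factors through $h$, and $\fsp\circ\varphi_t=e^{2t}\fsp$.

\begin{lem}\label{lem:bounded}
On $\Mod^s$ we have $0\leq f-\fsp\leq C$ and $0\leq\Delta\leq C$.
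\end{lem}

\begin{proof}
We may treat each stable summand separately. Let $\pi:\widetilde X\to X$ be a finite cover on which the $\lambda_i$ are sections of $\pi^*K_X$, and put
\begin{equation}\label{eq:flag}
 \E_j=\ker\big((\Phi-\lambda_1)\cdots(\Phi-\lambda_j)\big)\subset\pi^*\E .
\end{equation}
In the orthogonal splitting of this filtration $\Phi=\Phi_0+N$, where $\Phi_0$ is scalar on each block and $N$ is strictly triangular. The quotient $\pi^*\E/\E_j$ embeds in $\pi^*(\E\otimes K_X^j)$, and the maximal slope of $\E$ is bounded by semistability of $(\E,\Phi)$. So $-\deg\E_j\leq C\deg\pi$. If $p_j$ is the orthogonal projection to $\E_j$, the Chern--Weil formula expresses $-\deg\E_j$ as a positive multiple of $\|\bar\partial p_j\|^2+\|[\Phi,p_j]\|^2$. Since $|N|^2\leq\sum_j|[\Phi,p_j]|^2$, the number $f-\fsp=\|N\|^2/(2\deg\pi)$ is bounded.

Next, $2\Delta$ is the squared norm of the exact part of $(0,\Phi)$. A deformation $(0,\Psi)$ with $[\Phi^*,\Psi]=0$ is orthogonal to all exact ones. So it suffices to find, pointwise, a matrix commuting with $\Phi$ at distance $O(|N|)$ from $\Phi_0^*$. Order the real parts of the eigenvalues. Up to a scalar, $\operatorname{Re}\Phi_0=\sum d_jP_j$, where the $d_j$ are the gaps between them and the $P_j$ are spectral projections of $\Phi_0$ for half-planes. If $d_j>4|N|$, let $P_j'$ be the corresponding spectral projection of $\Phi$. Integrating $(z-\Phi)^{-1}N(z-\Phi_0)^{-1}$ along the vertical line through the middle of the gap gives $|P_j'-P_j|\leq C|N|/d_j$. Thus the sum of $d_jP_j'$ over these gaps approximates $\sum d_jP_j$ within $C|N|$. The imaginary part is treated in the same way.
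\end{proof}

Fix $v\in TZ^\circ$, and write $\Lev\psi=dd^c\psi(v,Jv)$ for the Levi form. Dots denote derivatives in $\tau$. Set
\begin{gather*}
 E=f\circ F_\tau,\qquad q=|Y|^2\circ F_\tau,\\
 v_\tau=dF_\tau(v),\qquad \ell=|v_\tau|^2,\qquad b=\la(c+sK)Y,v_\tau\ra .
\end{gather*}

\begin{lem}\label{lem:identities}
We have $\dot E=-cq$, and
\begin{align*}
 \Lev E&=s^2\ell-c\dot\ell, & dE(v)&=cb+s^2\la W_\tau,v_\tau\ra,\\
 \Lev q&=\ddot\ell+2s^2\ell, & dq(v)&=2s^2\la W_\tau,v_\tau\ra-\dot b .
\end{align*}
\end{lem}

\begin{proof}
Let $A=c+sK$. This is an isometry with $\dot AY=s^2W_\tau$ and $cA+\dot A=1$. The last relation gives the formula for $dE(v)=\la Y,v_\tau\ra$. By \eqref{eq:V} we have $\dot E=-cq$, and the covariant derivative of $v_\tau$ is $-ASv_\tau$. So $\dot\ell=-2\la ASv_\tau,v_\tau\ra$. From \eqref{eq:S},
$$
 S-J_\tau SJ_\tau=2cAS+\dot A,\qquad ASA=S-\dot A .
$$
As $F_\tau$ is holomorphic, $\Lev E=\la(S-J_\tau SJ_\tau)v_\tau,v_\tau\ra=-c\dot\ell+s^2\ell$. Differentiating in $\tau$ gives $\Lev q$. Finally,
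$$
 \dot b=\la\dot AY-ASAY,v_\tau\ra-\la AY,ASv_\tau\ra=2s^2\la W_\tau,v_\tau\ra-2\la SY,v_\tau\ra,
$$
and $dq(v)=2\la SY,v_\tau\ra$.
\end{proof}

The function $E$ decreases with $|\tau|$. So it has limits $E_\pm\geq0$ as $\tau\to\pm\infty$, and $Q=\int_\R q\,d\tau$ is finite. Write $c_T,s_T$ for the values of $c,s$ at $\tau=T>0$.

\begin{lem}\label{lem:constant}
Outside a pluripolar subset of $Z^\circ$, the function $E_++E_-$ equals a constant $a$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:identities}, $\Lev(\Delta\circ F_\tau)=-\frac12s^2\frac d{d\tau}(\dot\ell/s^2)$. Integration by parts shows that
\begin{equation}\label{eq:Psi}
 \Psi_T=f-\int_{-T}^T\frac{c_T-|c|}{s^2}\,\Delta\circ F_\tau\,d\tau\quad\text{satisfies}\quad \Lev\Psi_T=\frac{\ell(T)+\ell(-T)}2 .
\end{equation}
So $\Psi_T$ is psh. The weight $(c_T-|c|)/s^2$ lies in $[0,1]$, and tends to $\frac12$ when $|\tau|$ and $T-|\tau|$ are large. Since $\Delta\circ F_\tau=E-q/2$, the locally uniformly bounded functions $\Psi_T/T$ tend pointwise to $-(E_++E_-)/2$. By \cite{BT}, this limit agrees with a psh function outside a pluripolar set. That function is bounded above on a connected quasi-projective manifold, so it is constant.
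\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twistor}]
Define
$$
 P_T=\int_{-T}^Tq\,d\tau+\frac{E(T)+E(-T)}{c_T},\qquad R_T=2\int_{-T}^Tq\,d\tau+\frac{q(T)+q(-T)}{c_T}.
$$
Let $\varpi_T$ be the measure $2s^2d\tau$ on $[-T,T]$ plus point masses $s_T^2/c_T$ at both ends. By Lemma~\ref{lem:identities} the boundary terms in $\dot\ell$ and $b$ cancel, and
$$
 \Lev P_T=\int|v_\tau|^2d\varpi_T,\quad dP_T(v)=\int\la W_\tau,v_\tau\ra\,d\varpi_T,\quad R_T=\int|W_\tau|^2d\varpi_T .
$$
Hence for every $\beta\in\R$
\begin{equation}\label{eq:square}
 \Lev P_T-2\beta\,dP_T(v)+\beta^2R_T=\int|v_\tau-\beta W_\tau|^2d\varpi_T .
\end{equation}
We have $dP_T/dT=-(E(T)+E(-T))s_T^2/c_T^2$. So $P_T$ decreases to a psh function
$$
 P=Q+E_++E_-=2f+\int_0^\infty\big(2f-E(\tau)-E(-\tau)\big)\frac{s^2}{c^2}\,d\tau .
$$
By Lemma~\ref{lem:constant}, $P-a=Q$ outside a pluripolar set. It follows that $P\geq a$ everywhere. We set
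$$
 u=\tfrac12\sqrt{P-a}.
$$
Property (2) holds because $Q=0$ on $\Hdg$. From $\frac d{d\tau}(E/s^2)=2c\,(\Delta\circ F_\tau)/s^2$ and Lemma~\ref{lem:bounded} we get $s^2f\leq E\leq s^2f+Cc^2$. The second formula for $P$ gives $4f-2C\leq P\leq4f$, which proves (1).

Now work in a holomorphic chart, with $v$ and $\beta$ constant. Average \eqref{eq:square} over $T\in[T_1,T_1+1]$ and let $T_1\to\infty$. By dominated convergence we obtain, in the sense of distributions and for every $T_0$,
\begin{equation}\label{eq:distribution}
 \Lev Q-2\beta\,dQ(v)+2\beta^2Q\geq\int_{-T_0}^{T_0}|v_\tau-\beta W_\tau|^2\,2s^2d\tau .
\end{equation}
Suppose that on an open set the right side is at least $\delta|v|^2$ for all $v$ and $\beta$, where $\delta\geq0$ and $|v|$ is the Euclidean norm. The same bound then holds with $Q$ replaced by $Q'$, a mollification of $Q$ plus a small positive constant. At a given point, rotate $v$ so that $dQ'(Jv)=0$, and take $\beta=dQ'(v)/2Q'$. This gives $\Lev\sqrt{Q'}\geq\delta|v|^2/(2\sqrt{Q'})$. The case $\delta=0$ shows in the limit that $u$ is psh.

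Finally let $z\in Z^\circ$. If $Y(z)=0$ then \eqref{eq:equality} is trivial at $z$. Otherwise $u$ is bounded below by a positive constant near $z$. If the right side of \eqref{eq:distribution} is positive definite in $(v,\beta)$ at $z$, we may take $\delta>0$ near $z$, and then $\int u\,\MA(u)>0$. So under the hypothesis of (3) it has a null vector for each $T_0$. Evaluating at $\tau=0$ shows that this vector is a multiple of $(Y,1)$, which is \eqref{eq:equality}.
\end{proof}

The paths $\tau\mapsto F_\tau(z)$ are meridians of the $\C^\times$-invariant sections of twistor space studied in \cite{BBHR}.

\section{Small points}\label{sec:small}

The argument of this section follows the variational method of \cite{Zh3}, in the pluripotential form of \cite{BB}.

\begin{prop}\label{prop:small}
Let $Z\subset\Mod$ be an irreducible closed subvariety over $\Qb$ of dimension $m\geq1$ that meets $\Mod^s$. Suppose that it has a generic sequence $(z_j)$ with $\hat h(z_j)\to0$. Then $Z_\C$ satisfies \eqref{eq:equality}, and $\Hdg\cap Z^\circ\neq\emptyset$.
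\end{prop}

\begin{proof}
Choose a totally imaginary field of definition and regard $Z$ as a scheme over $\Q$. Its complex points then form the disjoint union of the conjugates of $Z$. Choices below are made on one member of each complex conjugate pair and carried over to the other. Let $u$ be given on each conjugate by Proposition~\ref{prop:twistor}.

Fix a large $R$, put $\varepsilon=R^{-2}$, and take $\overline L$ and $g=g_\infty$ from Proposition~\ref{prop:green}. Let $\overline Z\supset Z^\circ$ be a smooth projective model to which $[1:\bt]$ and the morphism of that proposition extend. The pull-back of $L$ is nef, and it is big because $g$ is proper on the affine variety $Z$. Since $g\leq C\log(2+|\bt|)$ with $C$ independent of $R$, the degree $L^m$ is bounded independently of $R$.

Pass to a subsequence such that the uniform measures on the Galois orbits of the $z_j$ converge to a measure $\mu$ on $\overline Z(\C)$. It is supported over $\Hdg$ and gives the same mass to each conjugate. Away from a neighbourhood of $\Hdg$ we have $g\leq C\log(1+\dist(\bt,\bt(\Hdg)))$. Together with the bound on $g_p$ this gives
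\begin{equation}\label{eq:limit}
 h_{\overline L}(z_j)\to\int g\,d\mu .
\end{equation}
The Weil heights of the $\bt(z_j)$ are bounded and the sequence is generic, so every height on $\overline Z$ is bounded along it.

\begin{lem}\label{lem:variation}
Let $\overline M$ be a semipositive adelic $\Q$-line bundle on $\overline Z$, with $M$ nef and big and with archimedean curvature $\omega$. Let $\phi$ be a bounded $\omega$-psh function and $\omega_\phi=\omega+dd^c\phi/2\pi$. Then
$$
 \liminf h_{\overline M}(z_j)+\int\phi\,d\mu\geq\frac1{(m+1)M^m}\Big(\overline M^{m+1}+\sum_{i=0}^m\int\phi\,\omega_\phi^i\wedge\omega^{m-i}\Big).
$$
Moreover, $\mu$ does not charge pluripolar sets.
\end{lem}

\begin{proof}
For $M$ ample and $\phi$ continuous this is (A1), applied to the metric multiplied by $e^{-\phi}$. A psh metric on an ample bundle is a decreasing limit of continuous ones \cite{BK}, and both sides pass to the limit \cite{BT}. In general, add a small multiple of an ample bundle and let the multiple tend to $0$.

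Now let $M$ be ample with $\omega$ K\"ahler, and let $\mathcal N$ be pluripolar. There is an $\omega$-psh function $\psi\leq0$ equal to $-\infty$ on $\mathcal N$ \cite{GZ}. Take $\phi=k^{-1}\max(\psi,-k^2)$ with $k\geq1$. Each $\omega_\phi^i\wedge\omega^{m-i}$ is at most $\omega^m$ plus a measure of mass $O(1/k)$, and $|\phi|\leq\min(k,|\psi|)$. So the right side is bounded below as $k\to\infty$. But $\int\phi\,d\mu\leq-k\mu(\mathcal N)$.
\end{proof}

We have $u\geq\sqrt f-C/\sqrt f$. So there is a $\delta=O(1/R)$ such that $(1-2\varepsilon)u\geq g-\delta$ on $\{R<\sqrt f<2R\}$. Therefore
$$
 w=\begin{cases}(1-2\varepsilon)u&\text{on }\{\sqrt f<2R\},\\ \max\big((1-2\varepsilon)u,\;g-\delta\big)&\text{on }\{\sqrt f>R\}\end{cases}
$$
is a non-negative psh function. Since $g\geq(1-\varepsilon)\sqrt f$, it equals $g-\delta$ where $f$ is large. Thus $\phi=w-g$ extends to a bounded $\omega$-psh function on $\overline Z$, where $\omega$ is the curvature of $\overline L$. As $\phi+\delta$ vanishes near the divisor at infinity, integration by parts gives
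$$
 \sum_{i=0}^m\int(\phi+\delta)\,\omega_\phi^i\wedge\omega^{m-i}=\int(w+\delta)\MA(w)-\int g\,\MA(g).
$$
By nefness and the last formula of (A1), $\overline L^{m+1}\geq\int g\,\MA(g)$. By Proposition~\ref{prop:twistor}(2) and Lemma~\ref{lem:variation}, $\int w\,d\mu=0$. Inserting these facts and \eqref{eq:limit} in Lemma~\ref{lem:variation}, we find $\int w\,\MA(w)\leq m\delta L^m$. In particular
$$
 (1-2\varepsilon)^{m+1}\int_{\{\sqrt f<2R\}}u\,\MA(u)=O(1/R).
$$
Letting $R\to\infty$ gives $\int u\,\MA(u)=0$, and hence \eqref{eq:equality}. Finally, $\mu$ does not charge $\overline Z\setminus Z^\circ$, so every conjugate of $Z^\circ$ meets $\Hdg$.
\end{proof}

\section{The case of equality}\label{sec:flat}

\begin{prop}\label{prop:flat}
Assume that $Z\subset\Mod_\C$ satisfies \eqref{eq:equality} and that $\Hdg\cap Z^\circ\neq\emptyset$. Then $f-\fsp$ is a constant $f_0$ on $Z$. Moreover, there is a holomorphic map $\Exp:\C^m\to Z$ with $\Exp(0)\in Z^\circ$ and
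\begin{equation}\label{eq:Exp}
 f(\Exp\zeta)=f_0+\tfrac12|\im\zeta|^2 .
\end{equation}
\end{prop}

We first show that $Z^\circ$ is foliated like a Grauert tube \cite{LS}. Such tubes need not be flat. Flatness will come from the compactness of the Hitchin fibres.

\subsection{The leaves}

Differentiate \eqref{eq:equality} covariantly at $\tau=0$. This gives $-KSY=-SKY-KY$, and by \eqref{eq:S} we get
\begin{equation}\label{eq:SY}
 SY=Y\quad\text{on }Z^\circ .
\end{equation}
So $\Delta$ is a constant $f_0$ on $Z^\circ$. The flow $\varphi_t$ is real analytic on $\Mod^s$ and tangent to $Z^\circ$, so it preserves $Z$ and $Z^\circ$. By \eqref{eq:SY} it multiplies $f-f_0=\frac12|Y|^2$ by $e^{2t}$. Since $f-\fsp$ is bounded, it follows that
\begin{equation}\label{eq:fsp}
 f-f_0=\tfrac12|Y|^2=\fsp\quad\text{on }Z^\circ .
\end{equation}

We also get $[Y,JY]=JY$ and $\nabla_{JY}JY=0$. Let $\psi_x$ be the flow of the Hamiltonian field $JY$ on $Z^\circ$. For $z\in Z^\circ$ with $Y(z)\neq0$, the \emph{leaf}
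$$
 \sigma_z(x+iy)=\varphi_{\log y}(\psi_{-x}z)
$$
sends $y\partial_y$ to $Y$ and $y\partial_x$ to $-JY$. So it is holomorphic, and its horizontal and vertical lines are geodesics.

The leaf is defined on the whole upper half-plane. Indeed, suppose that $\psi_{-x}z$ ceases to exist at $x=x_*$. It stays in a level set of $f$, so it accumulates only on the $\varphi_t$-invariant set $Z\setminus Z^\circ$. Take a regular function that vanishes on this set but not at $z$. Its pull-back by $\sigma_z$ tends to $0$ along the side $x=x_*$ of a half-strip, locally uniformly. So it vanishes identically, a contradiction.

For $x=x_1+ix_2\in\C$ and $y>0$, write $(x_2,y)=(rc,rs)$ with $r>0$, and define
$$
 H_z(x,y)=F_\tau(\sigma_z(x_1+ir)).
$$
By \eqref{eq:V} and \eqref{eq:equality}, $H_z$ sends $\partial_\tau$ to $-(c+sK)Y$, $r\partial_r$ to $W_\tau$, and $r\partial_{x_1}$ to $-J_\tau W_\tau=-JY/s$. Equivalently,
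\begin{equation}\label{eq:H}
 y\partial_y\mapsto Y,\qquad y\partial_{x_1}\mapsto-JY,\qquad y\partial_{x_2}\mapsto-KY .
\end{equation}
Thus $\gamma_z(x)=H_z(x,1)$ is $I$-holomorphic, and $H_z(x,y)=\varphi_{\log y}\gamma_z(x)$. The functions $f$ and $|Y|^2=y\partial_yf$ do not depend on $x$. Hence $\Delta\circ F_\tau=f_0$ on $Z^\circ$, and \eqref{eq:Psi} gives
\begin{equation}\label{eq:symmetric}
 |dF_\tau v|^2+|dF_{-\tau}v|^2=2|v|^2\qquad(v\in TZ^\circ).
\end{equation}
Also, $h\circ\gamma_z$ is bounded and holomorphic, hence constant.

\subsection{Recurrence in the Hitchin fibre}

Let $z\in Z^\circ$ be a point with $Y(z)\neq0$ near which $h|_{Z^\circ}$ has constant rank. Let $\mathcal T$ be a small connected neighbourhood of $z$ in its fibre of $h|_{Z^\circ}$.

\begin{lem}\label{lem:recurrence}
There are real numbers $a_k\to\infty$ such that $\gamma_p(x\pm ia_k)\to\gamma_p(x)$, with all derivatives in $(p,x)\in\mathcal T\times\C$, near every point of a dense subset of $\mathcal T\times\R$.
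\end{lem}

\begin{proof}
In this proof the complex structure is $I$. Let $\Sigma\subset T^*X$ be the spectral curve of $h(z)$, possibly non-reduced. The connected commutative group $G=\Pic^0(\Sigma)$ acts on the projective variety $h^{-1}(h(z))$ by tensor product. Let $\PP'$ be the Zariski closure of $\bigcup_pG\cdot\gamma_p(\C)$. It is irreducible by analyticity. Let $\PP$ be its normalization. The singular locus of $\PP'$ is $G$-invariant, so $\gamma_p(x)$ avoids it for a dense open set of $(p,x)\in\mathcal T\times\R$. For these $p$ the curve $\gamma_p$ lifts to $\PP$.

\emph{Step 1: a fibration over an abelian variety.} This is the construction of \cite{Bri}. Let $A^\vee$ be the image of the homomorphism
$$
 \chi:G\to\Pic^0(\PP),\qquad \chi(g)=g^*\LL\otimes\LL^{-1}.
$$
The Poincar\'e bundle gives a morphism $\alpha:\PP\to A$ to the dual abelian variety. It is equivariant for an action of $G$ by translations, and each $\chi(g)$ is pulled back from $A$. Let $O\subset\PP$ be a closed orbit. It is an abelian variety. Its stabilizer fixes a point, so it acts on $\PP$ through an affine group and has finite image under $\chi$. As $\LL|_O$ is ample, $A^\vee\to\Pic^0(O)$ has finite kernel. Dually, $\alpha(O)=A$.

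Take $N$ so that $\LL^N$ is very ample. Then $\mathcal V=\alpha_*\LL^N$ is a vector bundle, of rank $d$ say, and $g^*\mathcal V\cong\mathcal V\otimes\chi(g)^N$. Taking determinants shows that $\LL^{Nd}$ and $\alpha^*\det\mathcal V$ have the same Chern class on $O$. Rescale Chern forms so that the one of $\LL$ is $\omega_I$. Let $\Theta$ be the invariant form on $A$ representing $c_1(\mathcal V)/Nd$. Then $\Theta>0$, and $\alpha^*\Theta$ represents $c_1(\LL)$ on $O$.

\emph{Step 2: the Liouville form.} Let $\theta=\iota_Y(\omega_J+i\omega_K)$. On a deformation $(\dot{\bar\partial},\dot\Phi)$ its value is a fixed multiple of $\int_X\tr(\Phi\wedge\dot{\bar\partial})$. We claim that on $\PP$ it is the pull-back of a holomorphic $1$-form on $A$.

Let $\lambda$ be the tautological $1$-form on the normalization $\Sigma'$ of $\Sigma_{\mathrm{red}}$. Lift $[\bar\lambda]\in H^1(\Sigma',\mathcal O)$ to $\zeta\in H^1(\Sigma,\mathcal O)=\operatorname{Lie}G$. Let $B\to\PP$ be a smooth projective curve meeting the stable locus. After a finite cover, it carries a family $(\E,\Phi)$ of semistable Higgs bundles. The filtration \eqref{eq:flag} on $\widetilde X\times B$ has graded sheaves $\mathcal G_j$, on which $\Phi$ acts by $\lambda_j$. Let $\Gamma_j:H^1(\widetilde X,\C)\to H^1(B,\C)$ be the real operator defined by $c_1(\mathcal G_j)$.

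At a general point of $B$, compute $\dot{\bar\partial}$ in a trivialization that preserves the filtration. Then $\Phi$ and $\dot{\bar\partial}$ are both block triangular. Hence $(\deg\pi)\,\theta|_B$ is a fixed multiple of $\sum_j\Gamma_j(\lambda_j)$.

On the other hand, by Grothendieck--Riemann--Roch the class of $\LL^{\deg\pi}$ in $\Pic(B)_\Q$ is a fixed non-zero multiple of the push-forward of $\sum_j\mathrm{ch}_2(\mathcal G_j)$. An element of $G$ twists $\mathcal G_j$ by its pull-back under the map $\widetilde X\to\Sigma$ given by $\lambda_j$. So $(\deg\pi)\,d\chi(\zeta)|_B$ is a fixed non-zero multiple of $\sum_j\Gamma_j(\bar\lambda_j)$. Since $d\chi(\zeta)\in\alpha^*H^1(A,\mathcal O)$ and $B$ is arbitrary, complex conjugation proves the claim.

\emph{Step 3: an inequality.} Let $\vartheta$ be the invariant $(1,1)$-form on $A$ given by $\vartheta(v,Iv)=|\theta(v)|^2/(2\fsp(z))$. We have $|\theta(v)|^2\leq2f|v|^2$ and $\varphi_t^*\theta=e^t\theta$. By Lemma~\ref{lem:bounded}, on the stable part of $\PP$
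$$
 \omega_I+dd^c\int_0^tf\circ\varphi_{t'}\,dt'=\varphi_t^*\omega_I\geq(1+Ce^{-2t})^{-1}\alpha^*\vartheta .
$$
By (H5) the left side has continuous local potentials on $\PP$. So the inequality extends to $\PP$ and restricts to $O$. Averaging over $O$ and letting $t\to\infty$, we get $\Theta\geq\vartheta$. By \eqref{eq:fsp} and \eqref{eq:H},
\begin{equation}\label{eq:null}
 \theta(\partial_{x_1}\gamma_p)=-2\fsp(z),\qquad \gamma_p^*\omega_I=\gamma_p^*\alpha^*\vartheta=2\fsp(z)\,dx_1\wedge dx_2 .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:null}, the Nevanlinna characteristic of $\gamma_p$ for the ample bundle $\LL$ grows at most quadratically. The same then holds for $\alpha\circ\gamma_p$, so this curve has a constant derivative $v_p$.

Pull $\PP\to A$ back by multiplication by $d$ on $A$, keeping the notation. Now $\det\mathcal V$ has a $d$-th root $\mathcal N$. The bundle $\mathcal U=\mathcal V^\vee\otimes\mathcal N$ is semi-homogeneous with trivial determinant. So it is homogeneous, and comes from a representation of $\pi_1(A)$ \cite{Muk}. Choosing commuting logarithms, we identify it with the trivial smooth bundle with operator $\bar\partial+\mathsf B$, where $\mathsf B$ has constant coefficients. The variety $\PP$ embeds in the bundle of lines of $\mathcal U$, with tautological bundle $\LL^{-N}\otimes\alpha^*\mathcal N$.

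Along $\gamma_p$, this line bundle has constant curvature $N\gamma_p^*\alpha^*(\Theta-\vartheta)\geq0$. So it has a holomorphic frame $\mathsf s$ of norm $e^{-\delta|x|^2}$ with $\delta\geq0$. Its metric is continuous on the compact space $\PP$, so this norm is comparable to the Euclidean norm of $\mathsf s:\C\to\C^d$. Thus $\mathsf s$ is a bounded solution of
$$
 \partial\mathsf s/\partial\bar x+\mathsf B(\bar v_p)\,\mathsf s=0 .
$$
Its Fourier transform has finite support. Being bounded, $\mathsf s$ is therefore a finite sum $\sum\mathsf s_j\chi_j(x)$. Here $\mathsf s_j$ is an eigenvector of $\mathsf B(\bar v_p)$, and $\chi_j$ is the unitary character of $\C$ determined by its eigenvalue. Such a sum does not tend to $0$, so $\delta=0$.

Hence $v_p$ is a null vector of $\Theta-\vartheta\geq0$. Since $\Theta>0$ and $\vartheta$ has rank one, the null space is a line. By \eqref{eq:null}, $v_p=v$ is independent of $p$. For $x'\in\C$, let $\mathsf R_{x'}$ be the diffeomorphism of $A\times\mathbb P^{d-1}$ that translates by $x'v$ and multiplies the generalized eigenspaces of $\mathsf B(\bar v)$ by the corresponding $\chi_j(x')$. Then $\gamma_p(x+x')=\mathsf R_{x'}\gamma_p(x)$. The maps $\mathsf R_{x'}$ form a subgroup of a compact torus, so $\mathsf R_{\pm ia_k}$ tends to the identity for some $a_k\to\infty$.
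\end{proof}

\subsection{Flatness}

\begin{lem}\label{lem:curvature}
The curvature tensor of $Z^\circ$ satisfies $R^Z(\,\cdot\,,JY)JY=0$.
\end{lem}

\begin{proof}
It suffices to prove this at points $z$ as above. Let $\mathcal K=T_z\mathcal T$. We first show $\dim_\R\mathcal K\geq m$. By \eqref{eq:growth}, the component $h_j=\tr\Phi^j$ satisfies $|dh_j(v)|\leq Cf^{(j-1)/2}|v|$. Since $h_j\circ\varphi_t=e^{jt}h_j$, we get $e^t|dh(v)|\leq C|d\varphi_t v|$ for $t\geq0$. But $\varphi_t^*\omega_J=e^t\omega_J$, so at least $m$ singular values of $d\varphi_t$ on $T_zZ$ are at most $e^{t/2}$. Hence $dh$ has real rank at most $m$ on $T_zZ$.

For $v\in T_zZ$, let $\xi_v$ be the derivative of $\sigma_z$ with respect to $z$ in the direction $v$. It is a holomorphic section of $\sigma_z^*TZ$ and a Jacobi field along horizontal lines, and
\begin{equation}\label{eq:pairing}
 \omega_J(\xi_v,\xi_{v'})=y\,\omega_J(v,v').
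\end{equation}
For $v\in\mathcal K$, let $\eta(x,y)=|\partial_vH_z(x,y)|^2+|\partial_vH_z(\bar x,y)|^2$. By \eqref{eq:symmetric} this equals $2|\xi_v(x_1+ir)|^2$, where $r^2=x_2^2+y^2$. So
$$
 \partial_y\eta=\frac y{x_2}\,\partial_{x_2}\eta .
$$
Put $x_2=a_k$. By Lemma~\ref{lem:recurrence}, both derivatives converge to their values at $x_2=0$. Hence $\partial_y\eta=0$ at $x_2=0$, first on a dense set of $(z,x_1)\in\mathcal T\times\R$ and then everywhere. That is, $|\xi_v(x_1+iy)|$ is independent of $y$. By \eqref{eq:pairing}, $\mathcal K$ is isotropic, hence Lagrangian.

Choose a symplectic basis $v_i,v_i'$ of $T_zZ$ with $v_i\in\mathcal K$. The $\xi_{v_i}$ form a holomorphic frame whose Hermitian Gram matrix $\mathsf G(x_1)$ is real. Write $\xi_{v_j'}=\sum_i\mathsf M_{ij}\xi_{v_i}$ with $\mathsf M$ holomorphic. Then \eqref{eq:pairing} reads $\im\mathsf M=y\,\mathsf G(x_1)^{-1}$. This is harmonic, so $\mathsf G^{-1}$ is affine in $x_1$. It is positive definite on all of $\R$, so it is constant. Thus the frame is parallel and $\mathsf M$ is affine. All the Jacobi fields $\xi_v$ therefore have vanishing second derivative along horizontal lines, which proves the lemma.
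\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
The first assertion is \eqref{eq:fsp}. Let $z_0\in\Hdg\cap Z^\circ$, and let $S_Z$ be the Hessian of $f|_{Z^\circ}$. Differentiating $S_ZY=Y$ gives $S_Z^2=S_Z$ at $z_0$. Since $S_ZJ+JS_Z=J$, the operator $J$ exchanges the kernel and the image of this projection. Near $z_0$, the field $Y$ is a section of the rank $m$ bundle on which the eigenvalues of $S_Z$ are close to $1$, and it is transverse to the zero section. So $\mathcal F=\{Y=0\}$ is a real analytic submanifold of $Z^\circ$ near $z_0$, with normal bundle $JT\mathcal F$. The nearby flow lines of $Y$ are the normal geodesics.

For a unit vector $v\in T_p\mathcal F$, rescale a leaf $\sigma$ so that $\sigma(iy)=\exp_p(yJv)$. As $y\to0$, its horizontal lines converge near $x=0$ to the geodesic $\exp_p(xv)$, which therefore lies in $\mathcal F$. So $\mathcal F$ is totally geodesic, and Lemma~\ref{lem:curvature} gives $R^Z(\cdot,v)v=0$ in the limit. Hence $\mathcal F$ is flat. Let $\Exp$ be the complexification of a local isometry $(\R^m,0)\to(\mathcal F,z_0)$. For real $a$ and a real unit vector $v$, the map $w\mapsto\Exp(a+wv)$ has the same boundary values as a leaf, so it coincides with that leaf for $\im w>0$. This proves \eqref{eq:Exp} near $0$.

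It remains to extend $\Exp$. The antiholomorphic involution $\rho\mapsto\bar\rho^\vee$ fixes $\Hdg$, so $\C[\Mod]$ is generated by functions $t$ that are real on $\Hdg$. For the leaf $\sigma$ extending $\Exp(wv)$, the function $t\circ\sigma$ is bounded on $\{0<\im w<1\}$, and its vertical limits are real by (H1). By reflection it is entire. By \eqref{eq:growth} it is bounded by $Ce^{C|\im w|}$, uniformly in $v$. So the Taylor term of degree $k$ of $t\circ\Exp$ is at most $C(C/k)^k$ on the real unit sphere. On the complex unit sphere it is at most $2^k$ times larger. Thus $\Exp$ is entire, with values in $Z$. Identity \eqref{eq:Exp} extends by analyticity to the connected dense set $\Exp^{-1}(Z^\circ)$, and by continuity to $\C^m$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:MM}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Subsection~\ref{ssec:curves} we may assume that $X$ is a curve of genus at least $2$, and that $m=\dim Z\geq1$. Let $n_i$ be the ranks of the irreducible summands of the general point of $Z$. Then $Z$ is the image, under the finite direct sum map, of an irreducible $Z'\subset\Mod$ that meets $\Mod^s$. Small points are dense in $Z'$. There are only countably many subvarieties over $\Qb$, so $Z'$ has a generic sequence with $\hat h\to0$. Propositions~\ref{prop:small} and~\ref{prop:flat} apply to $Z'$. Composing with $Z'\to Z$, we obtain a holomorphic map $\Exp:\C^m\to Z$ satisfying \eqref{eq:Exp}.

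Let $Z_1\subset Z$ be a smooth dense Zariski open set over which $Z'\to Z$ is \'etale, with preimage in $Z'^\circ$. It is K\"ahler for $dd^cf$. By \eqref{eq:Exp}, $\Exp$ is a local isometry on $U=\Exp^{-1}(Z_1)$, the complement of a proper analytic subset. Let $\Pi$ be the group of Euclidean motions of $\R^m$ whose complexification leaves $\Exp$ invariant. It is discrete.

Two points of $U$ with the same image are related by a local holomorphic isometry that preserves $\Exp$. This isometry is affine and preserves $|\im\zeta|$, so it lies in $\Pi$. Hence $U/\Pi$ embeds in $Z_1$. The set $Z_1\cap\{f<f_0+1\}$ has finite volume by the Chern--Levine--Nirenberg inequality, applied on a resolution of $Z$. So $\R^m/\Pi$ has finite volume. By Bieberbach's theorems, the translations in $\Pi$ form a lattice $\Lambda\subset\R^m$ of finite index in $\Pi$.

Therefore $\Exp$ descends to $\mathbb T=\C^m/\Lambda\cong(\C^\times)^m$. By \eqref{eq:growth} and \eqref{eq:Exp} it has polynomial growth there, so it is algebraic. By \eqref{eq:Exp} it is proper, hence finite. The induced map $\mathbb T/(\Pi/\Lambda)\to Z$ is finite and birational, so it is the normalization.
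\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MM}]
For (1), apply Theorem~\ref{thm:main} to each component of the closure. For (2), the Zariski closures of the sets $\{\hat h<\varepsilon\}$ stabilize as $\varepsilon\to0$, and Theorem~\ref{thm:main} applies to each component of the limit.

Let $X$ be a curve of genus at least $2$ and $n\geq2$. Then $\MB$ is irreducible \cite{Sim2}. The function $f-\fsp$ vanishes at the trivial representation and is positive at any non-unitary point of $\Hdg$, such as those coming from uniformization. By Propositions~\ref{prop:small} and~\ref{prop:flat}, small points are not dense in $\MB$.
\end{proof}

\section{The Painlev\'e VI case}\label{sec:PVI}

Consider $\mathrm{SL}_2$-local systems on the projective line minus any four points. Fix local eigenvalues that are roots of unity different from $\pm1$, and let $N$ be a common multiple of their orders. The Betti space is the cubic surface
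$$
 \MB^{PVI}=\{x_1x_2x_3+x_1^2+x_2^2+x_3^2-s_1x_1-s_2x_2-s_3x_3+s_4=0\}
$$
studied in \cite{Sz}. The orbifold with four points of order $N$ is the quotient of a compact curve $X'$ by a finite group $G$. By Serre's construction, $G$ acts freely on some simply connected smooth projective variety $X''$. The fundamental group of $X=(X'\times X'')/G$ is that of the orbifold. So $\MB^{PVI}$ is a closed subvariety of $\MB(X,2)$ over $\Qb$, and it inherits $\hat h$.

\begin{prop}
If $\MB^{PVI}$ is smooth, then for some $\varepsilon>0$ its points with $\hat h<\varepsilon$ lie in a finite union of points and of curves with normalization $\C$ or $\C^\times$. In particular, this holds for its integral Hodge points.
\end{prop}

\begin{proof}
The curves of torus type are those listed. As in the proof of Theorem~\ref{thm:MM}, it suffices to show that the surface is not of torus type. It is the complement of a triangle in a smooth projective cubic \cite{Sz}. So it has Euler characteristic $6$ and a nowhere vanishing logarithmic $2$-form. Under a finite surjection from $(\C^\times)^2$ this form would pull back to a non-zero logarithmic form. That form is invariant, so it vanishes nowhere. The surjection would then be \'etale, and the Euler characteristic would be $0$.
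\end{proof}

\end{document}
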